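\documentclass{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\def\brgK{(\lie{g},K)}
\def\Zg{Z(\lie{g})}
\def\HC{\mathcal{H}_{G}}
\def\cA{\mathcal{A}}
\def\hA{\widehat{\mathcal{A}}}
\def\hZ{\widehat{Z}}
\def\hD{\widehat{\Delta}}
\def\cB{\mathcal{B}}
\def\tB{\widetilde{\mathcal{B}}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cW{\mathcal{W}}
\def\sD{\mathsf{D}}
\def\bK{\mathbf{K}}
\def\bH{\mathbf{H}}
\def\oX{\overline{X}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Tor{\mathrm{Tor}}
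\def\Wh{\mathrm{Wh}}
\def\gr{\mathrm{gr}\,}
\def\soc{\mathrm{soc}}
\def\rad{\mathrm{rad}}
\def\pH{{}^{p}\!H}

\title[Koszul algebras and Whittaker modules]
{Koszul algebras and the socle filtrations of the standard Whittaker
$\brgK$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a real reductive group of real rank $r$, linear or not.
The Harish-Chandra modules which have a non-singular generalized
infinitesimal character and satisfy $r$ suitable central equations
are shown to be the modules over a finite dimensional Koszul algebra.
For a split group these are the modules with a fixed infinitesimal
character, and for a complex group they form the category $\mathcal{O}$.
The socle filtration of every injective object is given by a closed
formula in Kazhdan-Lusztig-Vogan polynomials.
The corresponding module of Whittaker functions is self-adjoint and
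rigid for every $G$, and its indecomposable summands are exactly the
indecomposable projective-injective objects.
In particular, the socle filtrations of the standard Whittaker
$\brgK$-modules are determined for all split groups and all
non-singular infinitesimal characters.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Let $\mathbf{G}$ be a connected reductive algebraic group over $\R$, and
let $G$ be a Lie group with a homomorphism $G \to \mathbf{G}(\R)$ whose
kernel is finite and whose image is open.
Thus $G$ need not be connected, linear or quasi-split.
Fix an Iwasawa decomposition $G=KAN$, put $r=\dim A$, and take a unitary
character $\eta$ of $N$ which is non-trivial on each simple restricted
root space.
The group acts by the left translation $\ell$ on the Whittaker functions
\[
C^{\infty}(G/N;\eta)
=\{f \in C^{\infty}(G) \mid f(gn)=\eta(n)^{-1}f(g)\}.
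\]
The $K$-finite ones with infinitesimal character $\Lambda$ form the
{\it standard Whittaker $\brgK$-module} $I^{\circ}_{\eta,\Lambda}$.
Those of moderate growth form a submodule $I_{\eta,\Lambda}$.

The theory of Whittaker models describes the socle of
$I^{\circ}_{\eta,\Lambda}$.
By Kostant \cite{Kos} and Matumoto \cite{Mat}, an irreducible module
with infinitesimal character $\Lambda$
occurs in it exactly when it is {\it quasi-large}, that is, when its
Gelfand-Kirillov dimension is $\dim N$.
The higher floors of the socle filtration have been studied by
Taniguchi, who computed them for $U(n,1)$ and $Spin(n,1)$
(\cite{T1}, \cite{T2}).
In \cite{T3} he proved that, for a split linear group,
$I^{\circ}_{\eta,\Lambda}$ is self-adjoint, and is both injective and
projective among the modules with infinitesimal character $\Lambda$.
He also found its socle filtration for $SL(3,\R)$, $Sp(2,\R)$ and
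$G_{2}$ when $\Lambda$ is non-singular and integral.
The rank one computations show that self-adjointness can fail when $G$
is not split.
Two questions arise: what is the socle filtration in general,
and what is the correct statement for a non-split group?

Our answer to the second question is to impose only $r$ equations from
the center $\Zg$.
Let $\lie{h} \supset \lie{a}$ be a Cartan subalgebra of $\lie{g}$ and
$W$ the Weyl group of $(\lie{g},\lie{h})$.
Let $\HC[\Lambda]$ be the category of Harish-Chandra modules with
generalized infinitesimal character $\Lambda$, and let $\hZ$ be the
completion of $\Zg$ at $\Lambda$.
Suppose $\Lambda$ is non-singular.
Then $\hZ$ is the completion of $S(\lie{h})$ at $\Lambda$, so each
$H \in \lie{h}$ gives an element
\[
\nu(H)=H-\Lambda(H) \in \hZ,
\]
which acts on all modules in $\HC[\Lambda]$.
We call an $r$-dimensional subspace $\lie{s} \subset \lie{h}$
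{\it transversal} if no non-zero element of
$\bigcup_{w \in W} w\lie{a}^{\ast}$ vanishes on it.
A generic subspace is transversal.
Define
\[
\HC[\Lambda]^{\lie{s}}=\{V \in \HC[\Lambda] \mid \nu(\lie{s})V=0\}.
\]
Let $I^{\lie{s}}_{\eta,\Lambda}$ be the module of $K$-finite Whittaker
functions which have generalized infinitesimal character $\Lambda$ and
are killed by $\nu(\lie{s})$.

If $G$ is split, then $\lie{s}=\lie{h}$.
In this case $\HC[\Lambda]^{\lie{s}}$ is the category
$\HC[\Lambda]^{(1)}$ of modules with infinitesimal character $\Lambda$,
and $I^{\lie{s}}_{\eta,\Lambda}=I^{\circ}_{\eta,\Lambda}$.
If $G$ is complex, one of the two factors of $\lie{h}$ is transversal,
and $\HC[\Lambda]^{\lie{s}}$ is then a sum of regular blocks of the
category $\mathcal{O}$ (\cite{BG}).

Let $\Gamma$ index the irreducible modules $\oX(\gamma)$ of
$\HC[\Lambda]$, and let $d(\gamma)$ be the dimension of the split part
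of the Cartan subgroup attached to $\gamma$.
Let $p_{\gamma\delta}(v)$ be the local intersection cohomology
polynomials \eqref{eq:p}.
For a linear group these are the Kazhdan-Lusztig-Vogan polynomials
(\cite{LV}, \cite{Vogan}), written in the variable which records the
cohomological degree.
Define the inverse polynomials $m_{\gamma\epsilon}(v)$ by
\begin{equation}\label{eq:m}
\sum_{\gamma \in \Gamma} p_{\gamma\delta}(-v)\, m_{\gamma\epsilon}(v)
=\begin{cases} 1 & (\delta=\epsilon), \\ 0 & (\delta \neq \epsilon).
\end{cases}
\end{equation}
In the following three theorems $G$ is arbitrary, $\Lambda$ is
non-singular and $\lie{s}$ is transversal.

\begin{theorem}{\rm (Theorem~\ref{theorem:Koszul})}
\label{theorem:A}
The category $\HC[\Lambda]^{\lie{s}}$ is equivalent to the category of
finite dimensional modules over a finite dimensional Koszul algebra.
In this category,
\begin{equation}\label{eq:Ext}
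\sum_{i} \dim \Ext^{i}(\oX(\delta),\oX(\epsilon))\, v^{i}
=\sum_{\gamma \in \Gamma}
\frac{p_{\gamma\delta}(v)\, p_{\gamma\epsilon}(v)}
{(1-v^{2})^{r-d(\gamma)}}.
\end{equation}
\end{theorem}

Write $E(X)$ for the injective envelope of $X$ in
$\HC[\Lambda]^{\lie{s}}$.

\begin{theorem}{\rm (Theorem~\ref{theorem:socle})}
\label{theorem:B}
The multiplicity of $\oX(\epsilon)$ in the $(k+1)$-st floor of the socle
filtration of $E(\oX(\delta))$ is the coefficient of $v^{k}$ in
\begin{equation}\label{eq:c}
c_{\delta\epsilon}(v)
=\sum_{\gamma \in \Gamma}(1-v^{2})^{r-d(\gamma)}\,
m_{\gamma\delta}(v)\, m_{\gamma\epsilon}(v).
\end{equation}
\end{theorem}

\begin{theorem}{\rm (Theorem~\ref{theorem:Whittaker})}
\label{theorem:C}
\begin{enumerate}
\item
$I^{\lie{s}}_{\eta,\Lambda} \simeq \bigoplus_{X} E(X)^{\oplus b(X)}$,
where $X$ runs over the quasi-large irreducible modules and $b(X)$ is
the Bernstein degree.
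The contragredient of this module is $I^{\lie{s}}_{\eta,-\Lambda}$.
\item
For an irreducible $X$, the module $E(X)$ is projective if and only if
$X$ is quasi-large.
In that case it is rigid: its socle and radical filtrations coincide.
\end{enumerate}
\end{theorem}

For a split linear group, $I_{\eta,\Lambda}$ is also a known direct sum
of modules $E(X)$ (\cite[Corollary~2.8]{T3}).
So \eqref{eq:c} gives the socle filtrations of both standard Whittaker
modules.
Self-adjointness and the criterion for projectivity are proved for
singular $\Lambda$ as well (Theorem~\ref{theorem:self-adjoint}).
Koszulity can fail there.
For a non-split group we do not obtain a formula for the floors of the
smaller module $I^{\circ}_{\eta,\Lambda}$.
See Remark~\ref{remark:limits} for both points.

For the category $\mathcal{O}$, Koszulity is the theorem of Beilinson,
Ginzburg and Soergel \cite{BGS}, and the self-dual projective modules
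were classified by Irving \cite{Irving}.
For real groups, Soergel \cite{Soergel} conjectured a description of
$\HC[\Lambda]$ in terms of the dual group.
Bezrukavnikov and Vilonen \cite{BV} proved it for quasi-split groups and
regular integral $\Lambda$; see also \cite{IY}.
As they point out, their theorem yields a pair of Koszul dual rings
only in special cases, such as complex groups and the principal block
of a split group.
We use neither this theorem nor the dual group.

The proof of Koszulity follows \cite{BGS} in obtaining a grading from
Frobenius weights.
The geometric input is the pointwise purity of \cite{LV} and \cite{BB},
which also gives the purity of equivariant extension groups
(\cite{Virk}).
Deformed standard modules appear in \cite{BV}, and
Section~\ref{section:sheaves} is an instance of the formalism of
\cite{Kle}.
The new step is the reduction by $\lie{s}$ in
Section~\ref{section:reduction}.
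The resulting algebra is usually not quasi-hereditary, and its global
dimension is usually infinite.
Nevertheless Koszulity can be deduced from the linearity of the
standard modules, as it can for quasi-hereditary algebras (\cite{ADL}).
Self-adjointness is proved independently, by Poincar\'e duality on
$A \simeq K \backslash G/N$.
In Section~\ref{section:examples} we compare \eqref{eq:c} with a diagram
of \cite{T3} and give a non-split and a non-linear example.

We use the following notation.
Lie algebras are complexified, $\theta$ is the Cartan involution, and
$\lie{g}=\lie{k}+\lie{p}$.
A Harish-Chandra module is a $\brgK$-module of finite length, and $V^{c}$
is the contragredient of $V$.
For $u \in U(\lie{g})$, its leading term is $\sigma(u) \in S(\lie{g})$,
and $u^{t}$ is its image under the principal anti-automorphism.
For a finite dimensional representation $\tau$ of $K$ we put
$P_{\tau}=U(\lie{g}) \otimes_{U(\lie{k})} \tau$.
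For a sequence $z=(z_{1},\dots,z_{r})$ of central elements, $zV$ means
$\sum_{i} z_{i}V$.


\section{Self-adjointness of the Whittaker modules}
\label{section:self-adjoint}

In this section $\Lambda$ may be singular.

\begin{definition}
A sequence $z=(z_{1},\dots,z_{r})$ of non-constant elements of $\Zg$ is
{\it elliptic} if the $\sigma(z_{i})$ have no common zero in
$\lie{a}^{\ast} \setminus \{0\}$.
\end{definition}

Elliptic sequences exist by Noether normalization.
Fix one, and put $D=\prod_{i} \deg z_{i}$.
Let $\HC[\Lambda]^{z} \subset \HC[\Lambda]$ consist of the modules killed
by $z$.
Let $I^{z}_{\eta}$ be the module of $K$-finite Whittaker functions killed
by $z$, and $I^{z}_{\eta,\Lambda}$ its part with generalized
infinitesimal character $\Lambda$.

\begin{lemma}\label{lemma:regular}
The sequence $z$ is regular on $P_{\tau}$.
The quotient $P_{\tau}/zP_{\tau}$ has finite length, and each of its
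non-zero submodules has Gelfand-Kirillov dimension $\dim \lie{n}$.
\end{lemma}
\begin{proof}
We have $\gr P_{\tau}=S(\lie{p}) \otimes \tau$.
The common zeros of the $\sigma(z_{i})$ in $\lie{p}^{\ast}$ form the
nilpotent cone, whose dimension is $\dim \lie{p}-r=\dim \lie{n}$
(\cite{KR}).
Hence the $\sigma(z_{i})$ form a regular sequence on $\gr P_{\tau}$.
So $z$ is regular on $P_{\tau}$, and
$\gr(P_{\tau}/zP_{\tau})=\gr P_{\tau}/\sigma(z)\gr P_{\tau}$.
This module is Cohen-Macaulay of dimension $\dim \lie{n}$, so it has no
non-zero submodule of smaller dimension.
Each $K$-isotypic part of $\gr P_{\tau}$ is finite over
$S(\lie{p})^{K}$, hence over $\C[\sigma(z)]$.
Thus the quotient is admissible as well as finitely generated.
\end{proof}

For a $\lie{g}$-module $V$, put
\[
\Wh_{\eta}(V)=\{w \in V^{\ast} \mid w(Yu)=\eta(Y)w(u) \
(Y \in \lie{n},\ u \in V)\}.
\]
We need the following result, which involves only the underlying
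$\lie{g}$-modules.

\begin{theorem}[\cite{Kos}, \cite{Lynch}, \cite{Mat}]
\label{theorem:KLM}
The functor $\Wh_{\eta}$ is exact on Harish-Chandra modules.
For an irreducible $X$, the dimension of $\Wh_{\eta}(X)$ is $b(X)$ if
$X$ is quasi-large, and is zero otherwise.
\end{theorem}

For an open set $\Omega \subset A$, let $\cW(\Omega)$ be the space of
$K$-finite smooth functions on $K\Omega N$ with $f(gn)=\eta(n)^{-1}f(g)$.
It is a $\brgK$-module.
Each $K$-isotypic part of $\cW$ is a fine sheaf on $A \simeq \R^{r}$, and
statements about sheaves are understood one isotypic part at a time.

\begin{lemma}\label{lemma:Koszul complex}
The Koszul complex $\cW \to \cW^{\oplus r} \to \dots \to \cW$ of the
operators $\ell(z_{i})$ is a resolution of the constant sheaf with stalk
$I^{z}_{\eta}$.
The space $\Hom_{K}(\tau,I^{z}_{\eta})$ has dimension $D \dim \tau$, and
evaluation at the identity maps it bijectively onto
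$\Wh_{\eta}(P_{\tau}/zP_{\tau})$.
\end{lemma}
\begin{proof}
Restriction to $A$ gives
$\Hom_{K}(\tau,\cW(\Omega))=C^{\infty}(\Omega) \otimes \tau^{\ast}$.
Write $z_{i}$ according to
$U(\lie{g})=U(\lie{n})U(\lie{a})U(\lie{k})$.
The factors from $U(\lie{n})$ and $U(\lie{k})$ act by operators of order
zero.
So $\ell(z_{i})$ is a matrix differential operator with analytic
coefficients, and its principal symbol is the scalar
$\pm\sigma(z_{i})|_{\lie{a}^{\ast}}$.
These symbols form a regular sequence in $S(\lie{a})$, and the quotient
by them has dimension $D$.

Let $\mathcal{D}$ be the sheaf of analytic differential operators on $A$.
Passing to symbols, we see that the Koszul complex of free
$\mathcal{D}$-modules defined by the $\ell(z_{i})$ resolves an integrable
connection $\mathcal{N}$ of rank $D\dim\tau$.
Our complex therefore computes
$R\mathcal{H}om_{\mathcal{D}}(\mathcal{N},C^{\infty})$, which is the
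smooth de Rham complex of the dual connection.
By the Poincar\'e lemma it resolves a local system of rank $D\dim\tau$.
This local system is constant because $A$ is contractible.

The solutions are analytic, so the evaluation map is injective.
The quotient of $P_{\tau}$ by the elements $(Y-\eta(Y))u$,
$Y \in \lie{n}$, is $S(\lie{a}) \otimes \tau$.
On it $z_{i}$ has leading term $\sigma(z_{i})|_{\lie{a}^{\ast}}$.
Hence $\dim \Wh_{\eta}(P_{\tau}/zP_{\tau}) \leq D\dim\tau$, and the
evaluation map is bijective.
\end{proof}

In particular $I^{z}_{\eta}$ is admissible.
So it is the direct sum of the modules $I^{z}_{\eta,\Lambda}$, and each
of them has finite length.

\begin{theorem}\label{theorem:self-adjoint}
Let $z$ be elliptic with $z_{i}(\Lambda)=0$, and take injective envelopes
in $\HC[\Lambda]^{z}$.
\begin{enumerate}
\item
$I^{z}_{\eta,\Lambda} \simeq \bigoplus_{X} E(X)^{\oplus b(X)}$, the sum
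being over the quasi-large irreducible modules in $\HC[\Lambda]$.
\item
$(I^{z}_{\eta,\Lambda})^{c} \simeq I^{z^{t}}_{\eta,-\Lambda}$.
\item
For an irreducible $X$, the module $E(X)$ is projective if and only if
$X$ is quasi-large.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $V$ be a Harish-Chandra module killed by $z$.
Evaluation at the identity gives a natural map
$\Hom_{\lie{g},K}(V,I^{z}_{\eta}) \to \Wh_{\eta}(V)$.
It is bijective for $V=P_{\tau}/zP_{\tau}$ by
Lemma~\ref{lemma:Koszul complex}.
Every $V$ has a presentation by such modules and both functors are left
exact, so it is always bijective.
Theorem~\ref{theorem:KLM} now shows that $I^{z}_{\eta,\Lambda}$ is
injective, and gives its socle.
In particular its isomorphism class does not depend on $\eta$.

(2) Take sections with compact support in
Lemma~\ref{lemma:Koszul complex}, and fix an orientation of $A$.
We obtain
\[
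\Gamma_{c}(A,\cW)/z\Gamma_{c}(A,\cW)
\simeq H^{r}_{c}(A;I^{z}_{\eta}) \simeq I^{z}_{\eta}.
\]
These are isomorphisms of $\brgK$-modules, because $\lie{g}$ and $K$ act
by morphisms of the resolution.
Integration over $G/N$ defines an invariant pairing between the left hand
side and $I^{z^{t}}_{\eta^{-1}}$.
A function orthogonal to $\Gamma_{c}(A,\cW)$ is zero, so
$I^{z^{t}}_{\eta^{-1}}$ embeds in $(I^{z}_{\eta})^{c}$.
By Lemma~\ref{lemma:Koszul complex}, the two modules have the same finite
$K$-multiplicities.
So they are isomorphic.
Take the parts with generalized infinitesimal character $-\Lambda$, and
use (1) to replace $\eta^{-1}$ by $\eta$.

(3) By (1) and (2), $I^{z}_{\eta,\Lambda}$ is the contragredient of an
injective object.
So it and its direct summands are projective.
Conversely, a projective $E(X)$ is a direct summand of some
$P_{\tau}/zP_{\tau}$.
Then $X$ is quasi-large by Lemma~\ref{lemma:regular}.
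\end{proof}

If $G$ is split, generators of the maximal ideal of $\Lambda$ form an
elliptic sequence.
So (2) contains the first assertion of \cite[Theorem~7.4]{T3}.


\section{Realization by monodromic sheaves}
\label{section:sheaves}

From now on $\Lambda$ is non-singular, and $\lie{m}$ is the maximal ideal
of $\hZ$.
Choose $\tau$ containing a $K$-type of every irreducible module in
$\HC[\Lambda]$.
Then $P_{\tau}/\lie{m}^{n}P_{\tau}$ is a projective generator for the
modules killed by $\lie{m}^{n}$.
Hence $\HC[\Lambda]$ is the category of finite length modules over
$\hZ \otimes_{\Zg} \End(P_{\tau})^{\mathrm{op}}$.
Let $\hA$ be the basic algebra Morita equivalent to this algebra.
It is finite over $\hZ$.
By Lemma~\ref{lemma:regular},
\begin{equation}\label{eq:depth}
\mbox{an elliptic sequence contained in $\lie{m}$ is regular on $\hA$.}
\end{equation}

Write $\C=\Q \oplus \mathbb{V}$ and choose a total order on the
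$\Q$-vector space $\mathbb{V}$.
Accordingly $\Lambda=\Lambda_{0}+\Lambda_{1}$ with $\Lambda_{0}$
rational.
After conjugating $\Lambda$ and $\lie{s}$ by $W$, we may assume that each
positive root $\alpha$ satisfies either
$\langle \Lambda_{1},\check{\alpha} \rangle>0$, or
$\langle \Lambda_{1},\check{\alpha} \rangle=0$ and
$\langle \Lambda_{0},\check{\alpha} \rangle>0$.
For rational $\Lambda$ this is the usual dominance.

Let $\bK$ be the complexification of $K$ and $\cB$ the flag variety.
Let $\tB \to \cB$ be the base affine space, a torsor under the Cartan
torus $\bH$.
Let $\sD$ be the $\bK$-equivariant constructible derived category of
$\tB$.
By the localization theorem and the Riemann-Hilbert correspondence
(\cite[\S\S2--3]{BB}), $\HC[\Lambda]$ is equivalent to the category
$\cM \subset \sD$ of $\bH$-monodromic perverse sheaves with generalized
monodromy $\chi=\exp 2\pi i(\Lambda-\rho)$.
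Up to a fixed scalar, $\nu$ becomes the logarithm of the unipotent part
of the monodromy.
The category $\cM$ is closed under extensions in $\sD$.
We identify its objects with $\hA$-modules of finite length.

Let $O$ be a $\bK$-orbit on $\cB$, and let
$j:\widetilde{O} \to \tB$ be the inclusion of its preimage.
This is an affine morphism (\cite[4.1]{HMSW}), so $j_{!}$ and $j_{\ast}$
are exact on perverse sheaves.
A $\theta$-stable Cartan subalgebra of a Borel subalgebra $x \in O$
defines an involution $\theta_{O}$ of $\lie{h}$, with fixed subspace
$\lie{t}_{O}$.

The stack $\bK \backslash \widetilde{O}$ equals
$\bK_{x} \backslash \bH$.
Modulo its unipotent radical, the identity component of $\bK_{x}$ is a
torus isogenous to the subtorus of $\bH$ with Lie algebra $\lie{t}_{O}$.
So the stack is aspherical.
In its fundamental group, the image of $\pi_{1}(\bH)$ is central, of
finite index, and of rank $\dim \lie{h}/\lie{t}_{O}$.
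Consequently there are finitely many irreducible local systems $\cL$ on
it with monodromy $\chi$.
The local systems with generalized monodromy $\chi$ form a direct sum,
indexed by these $\cL$, of copies of the category of finite length
modules over the power series ring $\widehat{S}(\lie{h}/\lie{t}_{O})$.
This description also computes all higher extension groups on the stack.
We place local systems in the degree which makes them perverse.

Let $\Gamma$ be the set of pairs $\gamma=(O,\cL)$.
Put $S_{\gamma}=\widehat{S}(\lie{h}/\lie{t}_{O})$ and
$d(\gamma)=\dim \lie{h}/\lie{t}_{O}$.
For a local system $\mathcal{F}$ on $\bK \backslash \widetilde{O}$, write
$\mathcal{F}_{\gamma}$ for the $S_{\gamma}$-module which is its component
at $\cL$.
Define
\[
\Delta_{\gamma}=j_{!}\cL, \qquad
L_{\gamma}=j_{!\ast}\cL=\oX(\gamma), \qquad
\nabla_{\gamma}=j_{\ast}\cL,
\]
and let $e_{\gamma} \in \hA$ be the idempotent of $L_{\gamma}$.
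For rational $\Lambda$, the $\Delta_{\gamma}$ are the standard modules of
the Langlands classification (\cite{Vogan}, \cite{HMSW}).
Fix a total order on $\Gamma$ in which $\gamma<\delta$ whenever the orbit
of $\gamma$ lies in the boundary of the orbit of $\delta$.
Put
\begin{equation}\label{eq:p}
p_{\gamma\delta}(v)
=\sum_{i} \dim (\pH^{i}j^{!}L_{\delta})_{\gamma}\, v^{i},
\end{equation}
where $j$ belongs to $\gamma$.
This matrix is unitriangular, so \eqref{eq:m} has a unique solution.

\begin{lemma}\label{lemma:rational}
There is a $\theta$-stable Levi subgroup $\mathbf{L}$ such that $\cM$ is
equivalent to the analogous category for $\mathbf{L}$ with a monodromy of
finite order.
The equivalence is compatible with $\nu$ and with the functors
$j_{!},j_{\ast},j^{!},j^{\ast}$ for the orbits occurring in $\Gamma$.
\end{lemma}
\begin{proof}
We may suppose $\Gamma \neq \emptyset$.
The roots with $\langle \Lambda_{1},\check{\alpha} \rangle \geq 0$ define
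a parabolic subalgebra $\lie{q}_{x}$ containing each Borel subalgebra
$x$.
If the orbit $O$ of $x$ occurs in $\Gamma$, then $\Lambda$ is rational on
$\lie{t}_{O}$.
Hence $\theta_{O}\Lambda_{1}=-\Lambda_{1}$, and $\theta\lie{q}_{x}$ is
opposite to $\lie{q}_{x}$.
So $\lie{q}_{x}$ lies in the open $\bK$-orbit of the partial flag
variety.
This orbit is $\bK/\bK_{L}$, where $\bK_{L}$ is the preimage in $\bK$ of
the Levi subgroup $\mathbf{L}$ with Lie algebra
$\lie{q}_{x} \cap \theta\lie{q}_{x}$.

The complement of the preimage of this orbit carries no object with
generalized monodromy $\chi$.
Restriction is therefore an equivalence onto the corresponding category
on $\bK_{L} \backslash \tB_{L}$, where $\tB_{L}$ is the base affine space
of $\mathbf{L}$.
The character $\Lambda_{1}$ of $\lie{l}$ is negated by $\theta$.
So it defines a rank one local system on the torus
$\mathbf{L}/[\mathbf{L},\mathbf{L}]\bK_{L}$, and hence on
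$\bK_{L} \backslash \tB_{L}$.
Tensoring with its inverse changes $\chi$ to
$\exp 2\pi i(\Lambda_{0}-\rho)$.
\end{proof}

In arguments with sheaves we may therefore assume that $\chi$ has finite
order.
Then every $\cL$ has finite monodromy.
Verdier duality followed by complex conjugation fixes each $L_{\delta}$
and exchanges $j^{!}$ and $j^{\ast}$, so
\begin{equation}\label{eq:p star}
p_{\gamma\delta}(v)
=\sum_{i} \dim (\pH^{-i}j^{\ast}L_{\delta})_{\gamma}\, v^{i}.
\end{equation}

Let $\cL_{n}$ be the local system corresponding to
$S_{\gamma}/\lie{m}^{n}S_{\gamma}$, and put
$\hD_{\gamma}=\varprojlim_{n} j_{!}\cL_{n}$.
Since $j_{!}$ is exact, this $\hA$-module is free of finite rank over
$S_{\gamma}$, and $\hD_{\gamma}/\lie{m}\hD_{\gamma}=\Delta_{\gamma}$.

\begin{proposition}\label{proposition:stratified}
\begin{enumerate}
\item
$\hD_{\gamma}$ is the largest quotient of $\hA e_{\gamma}$ killed by all
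$e_{\delta}$ with $\delta>\gamma$.
\item
The left module $\hA$ has a finite filtration whose subquotients are
among the $\hD_{\gamma}$.
\item
For $V \in \cM$ there are natural isomorphisms
$\Ext^{i}_{\hA}(\hD_{\gamma},V) \simeq (\pH^{i}j^{!}V)_{\gamma}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a finitely generated $\hA$-module $M$ and $V \in \cM$, put
\[
T^{i}(M,V)=\varinjlim_{n} \Hom_{\sD}(M/\lie{m}^{n}M,V[i]).
\]
This is a $\delta$-functor in $V$, and also in $M$ by the Artin-Rees
lemma.
We have $T^{0}=\Hom$.
Since $\cM$ is closed under extensions, $T^{1}(M,V)=0$ for projective
$M$.
By dimension shifting, the natural map $\Ext^{i}_{\hA} \to T^{i}$ is
bijective for $i \leq 1$ and injective for $i=2$.
Adjunction and the description of sheaves on an orbit give
\begin{equation}\label{eq:T}
T^{i}(\hD_{\gamma},V)=(\pH^{i}j^{!}V)_{\gamma}.
\end{equation}
Suppose all composition factors of $V$ have index at most $\gamma$.
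Then the right hand side vanishes for $i>0$, and for $i=0$ its dimension
is the multiplicity of $L_{\gamma}$ in $V$.
This proves (1).
Also $T^{i}(\hD_{\gamma},\nabla_{\delta})$ is $\C$ if $i=0$ and
$\gamma=\delta$, and is zero otherwise.

For (2) we use Ringel's argument \cite{Ringel}.
We claim that a finitely generated $M$ with
$\Ext^{1}(M,\nabla_{\delta})=0$ for all $\delta$ has such a filtration.
Use induction on the largest $\gamma$ with $e_{\gamma}M \neq 0$.
Put $M'=\hA e_{\gamma}M$ and $M''=M/M'$.
If $\delta<\gamma$, then $\Hom(M',\nabla_{\delta})=0$, so
$\Ext^{1}(M'',\nabla_{\delta})=0$.
If $\delta \geq \gamma$, the same group vanishes by adjunction.
Thus $M''$ has a filtration, and so $\Ext^{2}(M'',\nabla_{\delta})=0$.
It follows that $\Ext^{1}(M',\nabla_{\delta})=0$ for all $\delta$.
By (1) there is a surjection $\hD_{\gamma}^{\oplus k} \to M'$ which is
bijective on the tops.
It induces bijections on $\Hom(\,\cdot\,,\nabla_{\delta})$.
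So its kernel has no non-zero map to any $\nabla_{\delta}$, and hence is
zero.
This proves the claim.

By (2), $T^{i}(\hA,\nabla_{\delta})=0$ for $i>0$.
The composition factors of $\nabla_{\delta}/L_{\delta}$ have index less
than $\delta$.
Since $T^{1}(\hA,\,\cdot\,)=0$, induction on $\delta$ gives
$T^{i}(\hA,L_{\delta})=0$ for all $i>0$.
Therefore $T^{i}=\Ext^{i}_{\hA}$ for every $i$, and (3) is \eqref{eq:T}.
\end{proof}

The same argument applies to the opposite category, with $j_{\ast}$ in
place of $j_{!}$.
It gives a quotient $\hD^{\circ}_{\gamma}$ of the right module
$e_{\gamma}\hA$ such that
\begin{equation}\label{eq:Tor}
\Tor_{i}^{\hA}(\hD^{\circ}_{\gamma},V)
\simeq (\pH^{-i}j^{\ast}V)_{\gamma}
\qquad (V \in \cM).
\end{equation}


\section{The grading by weights}
\label{section:weights}

For a graded module, $\langle j \rangle$ raises all degrees by $j$.
Irreducible modules are placed in degree zero.
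A graded module is {\it linear} if the $i$-th term of its minimal
projective resolution is generated in degree $i$ for every $i$.

\begin{proposition}\label{proposition:grading}
The algebra $\hA$ is the completion of a graded algebra
$\cA=\bigoplus_{k \geq 0} \cA_{k}$ with finite dimensional components,
such that
\begin{enumerate}
\item
$\cA_{0}=\bigoplus_{\gamma} \C e_{\gamma}$, and $\nu(\lie{h})$ acts
through $\cA_{2}$;
\item
$\hD_{\gamma}$ and $\hD^{\circ}_{\gamma}$ are the completions of linear
graded modules generated in degree zero.
\end{enumerate}
\end{proposition}
\begin{proof}
We assume that $\chi$ has finite order.
Identify $\C$ with an algebraic closure of the field of $l$-adic numbers,
and pass to $\overline{\mathbb{F}}_{q}$ by \cite[\S6.1]{BBD}, as in
\cite[\S4]{BB}.
This identifies $\cM$ and the morphism spaces of $\sD$ between its shifted
objects with their $l$-adic counterparts, compatibly with the functors
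attached to the orbits.
After enlarging $q$, all orbits and all $\cL$ are defined over
$\mathbb{F}_{q}$.
We may then give each $\cL$, and hence each $L_{\gamma}$, a Weil
structure which is pure of weight zero.

Pull-back by Frobenius is an autoequivalence of $\cM$ fixing each
$L_{\gamma}$.
Lift the Weil structures to the projective covers.
We get an automorphism $\phi$ of $\hA$ which fixes each $e_{\gamma}$ and
induces the Frobenius action on $\Ext(L_{\gamma},L_{\delta})$.
The space $\rad\,\hA/\rad^{2}\hA$ is dual to
$\bigoplus \Ext^{1}(L_{\gamma},L_{\delta})$, whose weights are integers
$\geq 1$ by \cite[5.1.14, 5.1.15]{BBD}.
So the weights of $\phi$ on $\rad^{n}\hA/\rad^{n+1}\hA$ are integers
$\leq -n$.
Let $\cA_{k}$ be the sum of the generalized eigenspaces of weight $-k$.
This is the required grading.
The logarithm of monodromy is a natural morphism $V \to V(-1)$, so it has
degree two.
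This proves (1).

Next we recall why $L_{\delta}$ is pointwise pure (\cite[\S5.2]{BB}).
Let $x \in O$, and let $\lie{n}_{x}$ be its nilradical.
The conormal space of $O$ at $x$ is
$\lie{p} \cap \lie{n}_{x} \subset \lie{n}_{x} \cap \theta\lie{n}_{x}$.
A multiple of $\check{\rho}+\theta_{O}\check{\rho}$ is a cocharacter of
$\bK_{x}$, and its weights on this space are positive.
So in the big cell around $x$ there is a transversal slice to $O$ which
is contracted to $x$ by $\mathbb{G}_{m}$.
The torsor $\tB$ is trivial over the big cell.
The restriction of $L_{\delta}$ to the slice is pure, and it is
equivariant for a finite cover of $\mathbb{G}_{m}$.
Its stalk at $x$ therefore equals its global cohomology
(\cite{Springer}).
The weights of the stalk are thus bounded both from above and from below,
and the stalk is pure.
The costalk is pure by duality.
Hence $\pH^{i}j^{!}L_{\delta}$ and $\pH^{i}j^{\ast}L_{\delta}$ are pure of
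weight $i$.

By Proposition~\ref{proposition:stratified}(1), $\hD_{\gamma}$ is the
quotient of $\hA e_{\gamma}$ by a $\phi$-stable submodule, so it is
graded.
The isomorphism in Proposition~\ref{proposition:stratified}(3) is
natural, so it commutes with Frobenius.
Thus $\Ext^{i}(\hD_{\gamma},L_{\delta})$ is pure of weight $i$ for every
$\delta$, which means that $\hD_{\gamma}$ is linear.
For $\hD^{\circ}_{\gamma}$ use \eqref{eq:Tor} in the same way.
\end{proof}

We keep the symbols $\hD_{\gamma}$ and $\hD^{\circ}_{\gamma}$ for these
graded $\cA$-modules.
Completion does not change their $\Ext$ or $\Tor$ groups with modules of
finite length.


\section{Behavior under the reduction by $\lie{s}$}
\label{section:reduction}

Fix a transversal $\lie{s}$ and put $R=\cA/\nu(\lie{s})\cA$.
The dual of $\lie{h}/\lie{t}_{O}$ is the split part of a $\theta$-stable
Cartan subalgebra, so it lies in some $w\lie{a}^{\ast}$.
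Therefore
\begin{equation}\label{eq:onto}
\lie{s} \to \lie{h}/\lie{t}_{O} \mbox{ is surjective for every orbit } O.
\end{equation}
By Proposition~\ref{proposition:stratified}(2), $R$ is then finite
dimensional.
The category $\HC[\Lambda]^{\lie{s}}$ is the category of finite
dimensional $R$-modules.

\begin{lemma}\label{lemma:flat}
Let $y=(y_{1},\dots,y_{r})$ be a sequence in $\lie{m}$ with
$\dim \hA/y\hA<\infty$.
Then $y$ is regular on $\hA$, and there is an elliptic sequence $z$ with
$z\hA=y\hA$.
\end{lemma}
\begin{proof}
Work in the image of $\hZ$ in $\hA$.
The ideal $(y)$ contains $\lie{m}^{k}$ for some $k$.
Choose $z'_{i} \in \Zg$ congruent to $y_{i}$ modulo $\lie{m}^{k+1}$, and
an elliptic sequence $(u_{i})$ in $\lie{m}$.
For large $n$ the sequence $z_{i}=z'_{i}+u_{i}^{n}$ is elliptic and is
still congruent to $y_{i}$.
Nakayama's lemma gives $(z)=(y)$.
By \eqref{eq:depth}, the depth of this ideal on $\hA$ is $r$.
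So any $r$ generators of it form a regular sequence on $\hA$.
\end{proof}

In particular every basis of $\lie{s}$ gives a regular sequence on $\cA$.

\begin{lemma}\label{lemma:linear}
The $R$-module $\Delta_{\gamma}$ is linear, and
\[
\sum_{i} \dim \Ext^{i}_{R}(\Delta_{\gamma},L_{\delta})\, v^{i}
=\frac{p_{\gamma\delta}(v)}{(1-v^{2})^{r-d(\gamma)}}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:onto}, $\nu(\lie{s})$ has a basis
$y_{1},\dots,y_{d},x_{1},\dots,x_{r-d}$, with $d=d(\gamma)$, such that
the $y_{i}$ are coordinates of $S_{\gamma}$ and the $x_{i}$ kill
$\hD_{\gamma}$.
The sequence $y$ is regular on both $\cA$ and $\hD_{\gamma}$.
Reducing the minimal resolution of $\hD_{\gamma}$ modulo $y$ gives a
linear resolution of $\Delta_{\gamma}$ over $\cA/y\cA$.
The multiplicities of the projective cover of $L_{\delta}$ in it are the
coefficients of $p_{\gamma\delta}$, by
Proposition~\ref{proposition:stratified}(3).

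Now divide by the $x_{i}$ one at a time.
Let $x$ be a central non-zero-divisor of degree two in a graded algebra
$B$, and put $B'=B/xB$.
Let $M$ be a graded $B'$-module which is linear over $B$.
The triangle $M\langle 2 \rangle[1] \to B' \otimes^{L}_{B} M \to M$ gives,
for irreducible $L$, the exact change of rings sequence
\[
\Ext^{i-2}_{B'}(M\langle 2 \rangle,L) \to \Ext^{i}_{B'}(M,L)
\to \Ext^{i}_{B}(M,L) \to \Ext^{i-1}_{B'}(M\langle 2 \rangle,L).
\]
Say that a class has weight $j$ if it is a graded extension by
$L\langle j \rangle$.
By induction on $i$, the group $\Ext^{i}_{B'}(M,L)$ has weight $i$, so
$M$ is linear over $B'$.
The last arrow goes from weight $i$ to weight $i+1$, so it is zero.
Thus the Poincar\'e series is divided by $1-v^{2}$.
\end{proof}

Let $D^{b}(R)$ be the bounded derived category of finite dimensional
graded $R$-modules.
For $C \in D^{b}(R)$ put
\[
s_{\gamma}(C)=H^{\ast}(\hD^{\circ}_{\gamma} \otimes^{L}_{\cA} C).
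\]
By \eqref{eq:Tor} this bigraded space is finite dimensional.
Moreover $s_{\gamma}(\Delta_{\delta})$ is $\C$ in bidegree $(0,0)$ if
$\gamma=\delta$, and is zero otherwise.

\begin{lemma}\label{lemma:peeling}
Every $C \in D^{b}(R)$ is an iterated extension of objects
$\Delta_{\gamma}\langle j \rangle[i]$.
The number of times this object is used is the dimension of the part of
$s_{\gamma}(C)$ in cohomological degree $-i$ and internal degree $j$.
\end{lemma}
\begin{proof}
Suppose $C \neq 0$, and let $\gamma$ be the largest index with
$e_{\gamma}H^{\ast}(C) \neq 0$.
The quotient maps $\cA e_{\gamma} \to \hD_{\gamma}$ and
$e_{\gamma}\cA \to \hD^{\circ}_{\gamma}$ induce isomorphisms
\begin{equation}\label{eq:open}
\Ext^{\ast}_{\cA}(\hD_{\gamma},C) \simeq e_{\gamma}H^{\ast}(C)
\simeq s_{\gamma}(C).
\end{equation}
Indeed, this holds for $C=L_{\delta}$ with $\delta \leq \gamma$ by
Proposition~\ref{proposition:stratified}(3) and \eqref{eq:Tor}, and it is
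preserved by shifts and cones.

Put $F=R \otimes^{L}_{\cA} \hD_{\gamma}$.
This is the Koszul complex of $\nu(\lie{s})$ on $\hD_{\gamma}$.
With the basis used in Lemma~\ref{lemma:linear}, we see that
$H^{0}(F)=\Delta_{\gamma}$, and that each $H^{-n}(F)$ is a direct sum of
copies of $\Delta_{\gamma}\langle 2n \rangle$.
There is a spectral sequence
\[
E_{2}^{k,n}=\Ext^{k}_{R}(H^{-n}(F),C)
\ \Longrightarrow\
\Ext^{k+n}_{R}(F,C)=\Ext^{k+n}_{\cA}(\hD_{\gamma},C),
\qquad n \geq 0.
\]
Its limit is non-zero by \eqref{eq:open}.
Let $k$ be the least integer with
$\Ext^{k}_{R}(\Delta_{\gamma},C) \neq 0$.
All terms of total degree less than $k$ vanish, and $E_{2}^{k,0}$ is the
only term of total degree $k$.
No differential leaves it, since $n \geq 0$.
So the edge map
$\Ext^{k}_{R}(\Delta_{\gamma},C) \to e_{\gamma}H^{k}(C)$ is bijective.

Hence there is a morphism $f:\Delta_{\gamma}\langle j \rangle[-k] \to C$
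for which $s_{\gamma}(f)$ is injective.
Let $C'$ be its cone.
Then $s_{\delta}(C')=s_{\delta}(C)$ for $\delta \neq \gamma$, and
$s_{\gamma}(C')$ is the quotient of $s_{\gamma}(C)$ by a line in bidegree
$(k,j)$.
Induction on $\sum_{\delta} \dim s_{\delta}(C)$ completes the proof.
\end{proof}


\section{Main theorems}
\label{section:main}

We keep a non-singular $\Lambda$ and a transversal $\lie{s}$.

\begin{theorem}\label{theorem:Koszul}
The finite dimensional algebra $R$ is Koszul, and \eqref{eq:Ext} holds.
The algebra $\hA$, which governs $\HC[\Lambda]$, is a flat deformation of
$R$ over $\widehat{S}(\lie{s})$.
\end{theorem}
\begin{proof}
Since $\hD^{\circ}_{\gamma}$ is linear, the part of
$s_{\gamma}(L_{\delta})$ in cohomological degree $-i$ has internal degree
$i$.
By \eqref{eq:p star} and \eqref{eq:Tor}, its dimension is the coefficient
of $v^{i}$ in $p_{\gamma\delta}$.
Lemma~\ref{lemma:peeling} therefore expresses $L_{\delta}$ as an iterated
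extension of the objects $\Delta_{\gamma}\langle i \rangle[i]$, with these
coefficients as multiplicities.

By Lemma~\ref{lemma:linear}, the group
$\Ext^{k}_{R}(\Delta_{\gamma}\langle i \rangle[i],L_{\epsilon})$ has
weight $k$.
So $\Ext^{k}_{R}(L_{\delta},L_{\epsilon})$ has weight $k$ for all
$k,\delta,\epsilon$.
This is Koszulity (\cite[Proposition~2.1.3]{BGS}).
The connecting maps in the long exact sequences preserve the weight and
change $k$, so they vanish.
Adding the series of Lemma~\ref{lemma:linear} gives \eqref{eq:Ext}.
Flatness follows from Lemma~\ref{lemma:flat}.
\end{proof}

A Koszul algebra is generated by its components of degree zero and one.
Hence, for a graded $R$-module with irreducible top, the radical
filtration is the filtration by degree.
For one with irreducible socle, the socle filtration is the filtration by
degree (\cite[Proposition~2.4.1]{BGS}).

The proof above gives
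$[L_{\delta}]=\sum_{\gamma} p_{\gamma\delta}(-v)[\Delta_{\gamma}]$ in the
graded Grothendieck group.
So $m_{\gamma\epsilon}(v)$ lists the multiplicities of $L_{\epsilon}$ in
the radical layers of $\Delta_{\gamma}$, a fact due to Beilinson and
Bernstein \cite{BB}.

\begin{theorem}\label{theorem:socle}
Let $P(L_{\delta})$ and $E(L_{\delta})$ be the projective cover and the
injective envelope of $L_{\delta}$ in $\HC[\Lambda]^{\lie{s}}$.
The coefficient of $v^{k}$ in the polynomial $c_{\delta\epsilon}(v)$ of
\eqref{eq:c} is the multiplicity of $L_{\epsilon}$ in each of
\[
\rad^{k}P(L_{\delta})/\rad^{k+1}P(L_{\delta}), \qquad
\soc^{k+1}E(L_{\delta})/\soc^{k}E(L_{\delta}).
\]
\end{theorem}
\begin{proof}
Let $h(v)$ be the matrix \eqref{eq:Ext}, and let $J$ be the diagonal
matrix with entries $(1-v^{2})^{r-d(\gamma)}$.
Then $h(v)={}^{t}p(v)\,J^{-1}p(v)$, and \eqref{eq:m} says that
$m(v)={}^{t}p(-v)^{-1}$.
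The linear resolution of $L_{\delta}$ gives
\[
[L_{\delta}]=\sum_{\epsilon} h_{\delta\epsilon}(-v)\,[Re_{\epsilon}].
\]
Hence the matrix with entries
$\sum_{k} \dim (e_{\epsilon}R_{k}e_{\delta})\,v^{k}$ is
\[
h(-v)^{-1}={}^{t}m(v)\,J\,m(v)=c(v).
\]
This matrix is symmetric.
Since $P(L_{\delta})=Re_{\delta}$ and
$E(L_{\delta})=(e_{\delta}R)^{\ast}$, both assertions follow.
\end{proof}

\begin{theorem}\label{theorem:Whittaker}
The assertions of Theorem~\ref{theorem:C} hold.
Moreover, let $L_{\delta}$ be quasi-large, and let $n$ be the largest
degree of the polynomials $c_{\delta\epsilon}$, $\epsilon \in \Gamma$.
Then $E(L_{\delta})$ has $n+1$ floors.
The degree $n$ is attained for a unique index $\widetilde{\delta}$, and
\begin{equation}\label{eq:symmetry}
E(L_{\delta}) \simeq P(L_{\widetilde{\delta}}), \qquad
c_{\widetilde{\delta}\epsilon}(v)=v^{n}c_{\delta\epsilon}(v^{-1})
\quad (\epsilon \in \Gamma).
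\end{equation}
\end{theorem}
\begin{proof}
By Lemma~\ref{lemma:flat} there is an elliptic $z$ with
$\HC[\Lambda]^{z}=\HC[\Lambda]^{\lie{s}}$.
Taking contragredients gives
$\HC[-\Lambda]^{z^{t}}=\HC[-\Lambda]^{\lie{s}}$.
So Theorem~\ref{theorem:self-adjoint} yields Theorem~\ref{theorem:C}(1)
and the criterion for projectivity.

If $L_{\delta}$ is quasi-large, the graded module
$E(L_{\delta})=(e_{\delta}R)^{\ast}$ is indecomposable and projective.
Both its socle and its top are then irreducible.
So both filtrations are the filtration by degree, and the module is
rigid.
Comparing the two descriptions of its floors in
Theorem~\ref{theorem:socle} gives the remaining assertions.
\end{proof}

The socle filtration depends only on the linear terms of the equations.
This allows us to use elements of $\Zg$ itself.

\begin{proposition}\label{proposition:other equations}
Let $y=(y_{1},\dots,y_{r})$ be a sequence in $\lie{m}$ whose image in
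$\lie{m}/\lie{m}^{2}=\lie{h}$ spans $\lie{s}$.
Then the graded algebra of $\hA/y\hA$ for the radical filtration is $R$.
Theorem~\ref{theorem:socle} and Theorem~\ref{theorem:C}(2) hold in the
category of modules of $\HC[\Lambda]$ killed by $y$.
The module of Whittaker functions which belong to this category
decomposes as in Theorem~\ref{theorem:C}(1).
\end{proposition}
\begin{proof}
Give $\hA$ the decreasing filtration by degree.
The initial forms of the $y_{i}$ form a regular sequence, so
$\gr(\hA/y\hA)=R$.
Since $R$ is generated in degrees zero and one, the induced filtration is
the radical filtration.
So the indecomposable projective left and right modules have the same
radical layers as for $R$.
This gives Theorem~\ref{theorem:socle}.

Lemma~\ref{lemma:flat} and Theorem~\ref{theorem:self-adjoint} give the
decomposition and the criterion for projectivity.
For a quasi-large $L_{\delta}$, the projective module $E=E(L_{\delta})$
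has $n+1$ floors, and its top is $L_{\widetilde{\delta}}$.
We have $\rad^{k}E \subset \soc^{n+1-k}E$, and the two modules have the
same length by \eqref{eq:symmetry}.
So $E$ is rigid.
\end{proof}

\begin{remark}\label{remark:limits}
(1) For every $G$, the category $\HC[\Lambda]^{(1)}$ consists of the
modules over the quotient of $R$ by $\dim \lie{h}-r$ central elements of
degree two.
This quotient is a quadratic algebra.
The module $I^{\circ}_{\eta,\Lambda}$ is a submodule of
$I^{\lie{s}}_{\eta,\Lambda}$ and inherits its socle filtration.
When $G$ is not split, \eqref{eq:c} gives only upper bounds for the
multiplicities in its floors.

(2) Theorem~\ref{theorem:A} does not extend to singular $\Lambda$.
For $SL(3,\R)$ and $\Lambda=\rho$, the five-floor injective envelope of
\cite[\S8, III]{T3} has exactly three large composition factors, all
isomorphic.
Translate it to $\Lambda=0$ by \cite[Theorem~3.3]{T3}.
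We get an indecomposable projective-injective module of length three with
isomorphic composition factors.
The algebra of its block is a local self-injective algebra of dimension
three.
So it is $\C[x]/(x^{3})$, which is not Koszul.
\end{remark}


\section{Examples}
\label{section:examples}

We record the radical layers of a standard module as
$\Delta_{\gamma}=\sum_{\epsilon} m_{\gamma\epsilon}(v)L_{\epsilon}$.
The floors of an injective envelope are recorded in the same way,
starting from the socle.
Then \eqref{eq:c} reads
\[
E(L_{\delta})=\sum_{\gamma}(1-v^{2})^{r-d(\gamma)}
m_{\gamma\delta}(v)\,\Delta_{\gamma}.
\]

\medskip
\noindent
\textbf{I. $G=Sp(2,\R)$, the block of the trivial representation.}

We number the irreducible modules as in \cite[\S8, I]{T3}, so that
$L_{0}$ is a large discrete series module.
The standard modules containing it are $\Delta_{0}=L_{0}$, with $d=0$,
the modules
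\begin{align*}
\Delta_{4}&=L_{4}+v(L_{0}+L_{1}), \\
\Delta_{5}&=L_{5}+v(L_{0}+L_{2}), \\
\Delta_{7}&=L_{7}+v(L_{4}+L_{5})+v^{2}L_{0}, \\
\Delta_{9}&=L_{9}+v(L_{4}+L_{5}+L_{6})+v^{2}(L_{0}+L_{1}),
\end{align*}
with $d=1$, and the principal series
\begin{align*}
\Delta_{10}&=L_{10}+v(L_{7}+L_{8}+L_{9})+v^{2}(2L_{4}+L_{5}+L_{6})
+v^{3}(L_{0}+L_{1}), \\
\Delta_{11}&=L_{11}+v(L_{2}+L_{3}+L_{9})+v^{2}(L_{4}+L_{5}+L_{6})
+v^{3}(L_{0}+L_{1}).
\end{align*}
Therefore
\begin{align*}
E(L_{0})
&=(1-v^{2})^{2}\Delta_{0}
+(1-v^{2})(v\Delta_{4}+v\Delta_{5}+v^{2}\Delta_{7}+v^{2}\Delta_{9})
+v^{3}(\Delta_{10}+\Delta_{11}) \\
&=L_{0}+v(L_{4}+L_{5})+v^{2}(L_{1}+L_{2}+L_{7}+L_{9}) \\
&\quad +v^{3}(L_{4}+L_{5}+L_{6}+L_{10}+L_{11})
+v^{4}(L_{0}+L_{3}+L_{8}+L_{9}) \\
&\quad +v^{5}(L_{4}+L_{6})+v^{6}L_{1}.
\end{align*}
This agrees with the seven-floor diagram found in \cite{T3}.

\medskip
\noindent
\textbf{II. $G=SU(2,1)$, the block of the trivial representation.}

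Here $r=1$ and $\lie{a}^{\ast}$ is spanned by a root.
The Casimir operator minus its eigenvalue has a transversal linear term,
because $\Lambda$ is non-singular.
By Proposition~\ref{proposition:other equations} we may work with the
modules of $\HC[\Lambda]$ on which the Casimir operator is a scalar.

The block contains a large discrete series module $D_{0}$, two other
discrete series modules $D_{\pm}$, two non-tempered infinite dimensional
modules $J_{\pm}$, and the trivial module $\C$.
The principal series are (cf.\ \cite{Col})
\[
J_{\pm}+v(D_{0}+D_{\pm}), \qquad \C+v(J_{+}+J_{-})+v^{2}D_{0}.
\]
We obtain
\[
E(D_{0}) \simeq
\begin{matrix}
D_{0} \\
J_{+} \oplus J_{-} \\
D_{0} \oplus D_{+} \oplus D_{-} \oplus \C \\
J_{+} \oplus J_{-} \\
D_{0}
\end{matrix}.
\]
The diagram is symmetric although the group is not split.

\medskip
\noindent
\textbf{III. The double cover of $SL(2,\R)$, $\Lambda=\rho/2$.}

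Consider the block containing the module $L_{0}$ of lowest weight $3/2$
and the module $L_{1}$ of highest weight $-1/2$.
Both are quasi-large.
We have $\Delta_{0}=L_{0}$ with $d=0$, and $\Delta_{1}=L_{1}+vL_{0}$ with
$d=1$.
Hence $E(L_{0})=L_{0}+vL_{1}$ and $E(L_{1})=L_{1}+vL_{0}$.
The permutation $\delta \mapsto \widetilde{\delta}$ exchanges the two
modules.


\begin{thebibliography}{99}

\bibitem{ADL}
\'Agoston, I.; Dlab, V.; Luk\'acs, E.:
Quasi-hereditary extension algebras.
Algebr. Represent. Theory \textbf{6} (2003), 97--117.

\bibitem{BB}
Beilinson, A.; Bernstein, J.:
A proof of Jantzen conjectures.
I. M. Gelfand Seminar, Adv. Soviet Math. \textbf{16}, Part 1 (1993),
1--50.

\bibitem{BBD}
Beilinson, A.; Bernstein, J.; Deligne, P.:
Faisceaux pervers.
Ast\'erisque \textbf{100} (1982).

\bibitem{BGS}
Beilinson, A.; Ginzburg, V.; Soergel, W.:
Koszul duality patterns in representation theory.
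J. Amer. Math. Soc. \textbf{9} (1996), 473--527.

\bibitem{BG}
Bernstein, J.; Gelfand, S. I.:
Tensor products of finite and infinite dimensional representations of
semisimple Lie algebras.
Compositio Math. \textbf{41} (1980), 245--285.

\bibitem{BV}
Bezrukavnikov, R.; Vilonen, K.:
Koszul duality for quasi-split real groups.
Invent. Math. \textbf{226} (2021), 139--193.
Corrected version: arXiv:1510.08343.

\bibitem{Col}
Collingwood, D. H.:
{\it Representations of rank one Lie groups}.
Research Notes in Mathematics, 137. Pitman, Boston, 1985.

\bibitem{HMSW}
Hecht, H.; Mili\v{c}i\'c, D.; Schmid, W.; Wolf, J. A.:
Localization and standard modules for real semisimple Lie groups I.
Invent. Math. \textbf{90} (1987), 297--332.

\bibitem{IY}
Ionov, A.; Yun, Z.:
Tilting sheaves for real groups and Koszul duality.
arXiv:2301.05409.

\bibitem{Irving}
Irving, R. S.:
Projective modules in the category $\mathcal{O}_{S}$: self-duality.
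Trans. Amer. Math. Soc. \textbf{291} (1985), 701--732.

\bibitem{Kle}
Kleshchev, A.:
Affine highest weight categories and affine quasihereditary algebras.
Proc. London Math. Soc. \textbf{110} (2015), 841--882.

\bibitem{Kos}
Kostant, B.:
On Whittaker vectors and representation theory.
Invent. Math. \textbf{48} (1978), 101--184.

\bibitem{KR}
Kostant, B.; Rallis, S.:
Orbits and representations associated with symmetric spaces.
Amer. J. Math. \textbf{93} (1971), 753--809.

\bibitem{LV}
Lusztig, G.; Vogan, D. A.:
Singularities of closures of $K$-orbits on flag manifolds.
Invent. Math. \textbf{71} (1983), 365--379.

\bibitem{Lynch}
Lynch, T. E.:
Generalized Whittaker vectors and representation theory.
Thesis, MIT, 1979.

\bibitem{Mat}
Matumoto, H.:
Whittaker vectors and the Goodman-Wallach operators.
Acta Math. \textbf{161} (1988), 183--241.

\bibitem{Ringel}
Ringel, C. M.:
The category of modules with good filtrations over a quasi-hereditary
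algebra has almost split sequences.
Math. Z. \textbf{208} (1991), 209--223.

\bibitem{Soergel}
Soergel, W.:
Langlands' philosophy and Koszul duality.
Algebra -- Representation Theory (Constanta, 2000), 379--414,
Kluwer, Dordrecht, 2001.

\bibitem{Springer}
Springer, T. A.:
A purity result for fixed point varieties in flag manifolds.
J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1984), 271--282.

\bibitem{T1}
Taniguchi, K.:
On the composition series of the standard Whittaker $\brgK$-modules.
Trans. Amer. Math. Soc. \textbf{365} (2013), 3899--3922.

\bibitem{T2}
Taniguchi, K.:
Socle filtrations of the standard Whittaker $\brgK$-modules of
$\mathrm{Spin}(r,1)$.
Kyoto J. Math. \textbf{55} (2015), 43--61.

\bibitem{T3}
Taniguchi, K.:
On the self-adjoint properties of the standard Whittaker
$\brgK$-modules.
arXiv:2607.08245.

\bibitem{Virk}
Virk, R.:
Some geometric facets of the Langlands correspondence for real groups.
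arXiv:1312.7483.

\bibitem{Vogan}
Vogan, D. A.:
Irreducible characters of semisimple Lie groups III.
Invent. Math. \textbf{71} (1983), 381--417.

\end{thebibliography}
\end{document}
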